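\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\bk}{\mathbf k}
\newcommand{\la}{\lessapprox}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ima}{Im}
\DeclareMathOperator{\rea}{Re}
\DeclareMathOperator{\dive}{div}

\title[Failure of energy scattering in 2D]{Failure of energy scattering for a class of short-range defocusing nonlinear Schr\"odinger equations in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{35Q55; 35B40}
\keywords{Nonlinear Schr\"odinger equation, Inhomogeneous nonlinearity, Scattering, Geometric optics}

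\begin{document}

\begin{abstract}
We study the defocusing equations
\[
i\partial_tu+\Delta u=|x|^{-b}|u|^\alpha u,\quad (t,x)\in\R\times\R^2,
\]
with short-range, mass-subcritical exponents. The classical case $b=0$ is included. We prove that energy scattering fails when $\alpha>1$, $b\geq0$ and $\alpha+b$ is close to $1$: there are solutions, arbitrarily small in $H^1$, which keep almost all of their mass in a disc of radius $o(t)$. In particular, the weight in the scattering theorem of Tsutsumi and Yajima cannot be removed. The solutions are built from infinitely many resonant interactions, in each of which waves of small mass act as a converging lens on a wave of fixed mass.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long time behavior of solutions to
\begin{equation}\label{INLS}
\left\{\begin{array}{rcl}
i\partial_tu+\Delta u&=&|x|^{-b}|u|^\alpha u,\quad (t,x)\in\R\times\R^2,\\
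u(0)&=&u_0\in H^1,
\end{array}\right.
\end{equation}
where $0\leq b<1$ and $\alpha>0$. The problem has a global solution, which is unique in $L^\infty_{\rm loc}H^1$, lies locally in the Strichartz spaces, and conserves
\[
M(u)=\int|u|^2dx,\qquad E(u)=\frac12\int|\nabla u|^2dx+\frac1{\alpha+2}\int|x|^{-b}|u|^{\alpha+2}dx.
\]
See \cite{Caz} for $b=0$ and \cite{GS,Guz,Dinh-w} for $b>0$. The scaling
\begin{equation}\label{scaling}
u_\lambda(t,x)=\lambda^{\frac{2-b}\alpha}u(\lambda^2t,\lambda x)
\end{equation}
preserves the mass when $\alpha+b=2$. A second threshold is $\alpha+b=1$. Along a ray $x=tv$, the potential $|x|^{-b}|u|^\alpha$ created by a free wave has size $t^{-\alpha-b}$, and the nonlinearity is called short-range when this is integrable.

At and above the first threshold the following is known.

\begin{theorem}[\cite{Nak,Dod,Dinh}]
Let either $b=0$ and $\alpha\geq2$, or $0<b<1$, $\alpha>2-b$ and $u_0$ be radial. Then there are $u_0^\pm\in H^1$ with $\|u(t)-e^{it\Delta}u_0^\pm\|_{H^1}\to0$ as $t\to\pm\infty$.
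\end{theorem}

The case $b=0$ is due to Nakanishi and to Dodson, and the case $b>0$ to Dinh. For non-radial data in the intercritical inhomogeneous problem, see Cardoso-Farah-Guzm\'an-Murphy \cite{CFGM}. In the long-range case nontrivial solutions are not asymptotically free; see Barab \cite{Barab}, and \cite{AySa} for $b>0$. Between the two thresholds, scattering is known for localized data.

\begin{theorem}[\cite{TY,BGTV}]\label{theo-TY}
Let $b=0$, $1<\alpha<2$, $u_0\in H^1$ and $|x|u_0\in L^2$. Then there are $u_0^\pm\in H^1$ with $\|u(t)-e^{it\Delta}u_0^\pm\|_{H^1}\to0$ as $t\to\pm\infty$.
\end{theorem}

Tsutsumi-Yajima proved the convergence in $L^2$, and Burq-Georgiev-Tzvetkov-Visciglia improved it to $H^1$. Shen-Wu \cite{SW} weakened the weight and proved almost sure scattering for randomized $L^2$ data. Lee \cite{Lee} showed that the scattering maps have limited regularity in the $L^2$ topology. To our knowledge, it has remained open whether all finite energy solutions scatter in this range, even for small data and $b=0$. The equation has no solitons and its interaction is repulsive, so the usual obstructions are absent.

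Our main result gives a negative answer.

\begin{theorem}\label{theo-main}
There is an absolute constant $\eta_0>0$ with the following property. Let
\[
\alpha>1,\qquad b\geq0,\qquad \eta:=\alpha+b-1\leq\eta_0.
\]
For every $\delta_0\in(0,1)$ there exist $u_0\in H^1(\R^2)$ with $0<\|u_0\|_{H^1}\leq\delta_0$ and $v\in\R^2$ such that the solution to \eqref{INLS} satisfies
\begin{equation}\label{trap}
\liminf_{t\to+\infty}\int_{|x-tv|\leq t^{1-\eta/4}}|u(t,x)|^2dx\geq(1-\delta_0)M(u_0).
\end{equation}
Consequently, for every $u_0^+\in L^2$,
\begin{equation}\label{noscat}
\liminf_{t\to+\infty}\|u(t)-e^{it\Delta}u_0^+\|^2_{L^2}\geq(1-\delta_0)M(u_0).
\end{equation}
If $b=0$, one can take $v=0$.
\end{theorem}

\begin{remark}
Thus asymptotic completeness fails, in $H^1$ and in $L^2$, for $i\partial_tu+\Delta u=|u|^\alpha u$ with $1<\alpha\leq1+\eta_0$. Solutions that spread sublinearly are allowed for in general decomposition theorems under the name of weakly localized states (see \cite{Sof,SS}). Theorem \ref{theo-main} shows that sublinear spreading occurs for a defocusing pure power with no potential.
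\end{remark}

\begin{remark}
We do not cover the whole range $1<\alpha+b<2$, and our solutions are not radial. The restriction on $\eta$ comes from losses $t^{C\eta}$ in the stability estimates.
\end{remark}

Let us describe the proof. Consider a wave of unit mass and width $\ell$ which expands linearly at time $t$. Its nonlinear time scale is $\tau\sim\ell^\alpha t^b$. Left alone, it eventually reaches $\tau\gg t$ and scatters. While $\tau\ll t$ still holds, we let it collide with auxiliary waves of small mass $\eps$ coming from far away. A resonance of high order moves all but $O(\eps)$ of its mass into a wave with a much flatter phase, and the excess curvature is carried off by waves of small mass. The new wave expands so slowly that $\tau\ll t$ persists until time $t^2$, when we repeat the operation. The masses $\eps$ are summable. The resonance is steered by a thin, strong front which sweeps across the wave. Its modulus is transported rigidly, so it acts as a control on the nonlinearity. It also keeps the solution away from zero wherever many waves overlap, which is important because $|z|^\alpha z$ is not smooth.

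We use several known ideas: resonant geometric optics \cite{JMR,CDS}, transfer of mass between designed resonant modes \cite{CKSTT}, rapidly oscillating controls \cite{AS}, and the construction of solutions backward from infinity \cite{Merle}. The energy in Lemma \ref{lem-lin} is a variable coefficient form of the Bogoliubov diagonalization used for instance in \cite{GNT}.

Section \ref{S2} reduces the problem to finding an approximate solution and proves the linear stability estimate. Section \ref{S3} constructs one collision. Section \ref{S4} joins the collisions and proves Theorem \ref{theo-main}. A non-resonance lemma is proved in the Appendix.

\section{Preliminaries}\label{S2}

We write $F(z)=|z|^\alpha z$, which is $C^2$ since $\alpha>1$. In exponents $C\eta$ the constant $C$ is absolute. Other constants may depend on $\alpha$ and $b$.

\subsection{From approximate to exact solutions}
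A pair $(q,r)$ is admissible if $\frac1q+\frac1r=\frac12$ and $2\leq r<\infty$. For such pairs and $t_0\in I$, the Strichartz estimate \cite{Caz} reads
\[
\|w\|_{L^q(I,L^r)}\lesssim\|w(t_0)\|_{L^2}+\|(i\partial_t+\Delta)w\|_{L^1(I,L^2)}.
\]
The linearization of \eqref{INLS} at a function $U$ is
\begin{equation}\label{lin}
i\partial_tw+\Delta w=|x|^{-b}\big(|U|^\alpha w+\alpha|U|^{\alpha-2}U\rea(\overline Uw)\big).
\end{equation}

\begin{proposition}\label{prop-exact}
Let $\delta=1/100$. Let $U\in C([t_*,\infty),L^2)$ be supported in $|x|\geq1$, and put $e=i\partial_tU+\Delta U-|x|^{-b}F(U)$. Assume that
\begin{itemize}
\item $\|U(t)\|_{L^\infty}\lesssim t^{-1+\delta}$ and $\|e(t)\|_{L^2}\lesssim t^{-2+\delta}$;
\item solutions to \eqref{lin} satisfy $\|w(t)\|_{L^2}\lesssim (t')^{\delta}\|w(t')\|_{L^2}$ for $t_*\leq t\leq t'$;
\item $U(T_k)$ is bounded in $H^1$ along a sequence $T_k\to\infty$.
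\end{itemize}
Then \eqref{INLS} has a solution with $\|u(t)-U(t)\|_{L^2}\leq t^{-3/4}$ for all large $t$.
\end{proposition}

\begin{proof}
Let $u_k$ be the solution with $u_k(T_k)=U(T_k)$. Then $w=u_k-U$ solves \eqref{lin} with a source $f$ satisfying $|f|\lesssim|e|+|x|^{-b}(|w|^2+|w|^{1+\alpha})$. For $\lambda\in\{2,1+\alpha\}$ and $b<1/21$, H\"older's inequality gives
\[
\||x|^{-b}|w|^\lambda\|_{L^2}\lesssim\|w\|_{L^{2\lambda}}^\lambda+\|w\|^\lambda_{L^{2.1\lambda}}.
\]
The corresponding admissible exponents satisfy $\frac12\leq\frac\lambda q\leq1$. Let $I_t=[t,\min(2t,T_k)]$, and let $Y(t)$ be the largest of the norms of $w$ on $I_t$ for these four pairs and for $(\infty,2)$.

Suppose that $Y(t)\leq t^{-3/4}$ on $[t_0,T_k]$. On this interval
\[
\|f\|_{L^1(I_t,L^2)}\lesssim t^{-1+\delta}+t^{1/2}t^{-3/2}\lesssim t^{-1+\delta}.
\]
Duhamel's formula for \eqref{lin} and a dyadic sum give $\|w(t)\|_{L^2}\lesssim t^{-1+2\delta}$. The Strichartz estimate then gives $Y(t)\lesssim t^{-1+3\delta}$. By continuity, $Y(t)\leq t^{-3/4}$ down to a time independent of $k$. The $u_k$ are bounded in $L^\infty H^1$ by the conservation laws. By the Arzel\`a-Ascoli theorem, a subsequence converges weakly in $H^1$ at each time to a solution $u$, and the bound passes to the limit.
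\end{proof}

\subsection{Beams}
Let $\varphi_0$ be smooth and real on a disc. While $I+(t-t_0)\nabla^2\varphi_0>0$, the rays $x=z+(t-t_0)\nabla\varphi_0(z)$ carry a solution to $\partial_t\varphi+\frac12|\nabla\varphi|^2=0$ with $\varphi(t_0)=\varphi_0$. We call $z$ the \emph{label} of the ray. A \emph{beam} is a function $ae^{i\varphi/2}$, where $a$ is $C^2$, is compactly supported among these rays and away from $x=0$, and solves
\[
i\big(\partial_t+\nabla\varphi\cdot\nabla+\tfrac12\Delta\varphi\big)a=|x|^{-b}F(a).
\]
A beam solves \eqref{INLS} with error $e^{i\varphi/2}\Delta a$. Let $\mathcal J$ be the Jacobian of $z\mapsto x$. The \emph{profile} of the beam is $\mathcal A=\mathcal J^{1/2}a$, regarded as a function of the label. It evolves by
\begin{equation}\label{profile}
\mathcal A(t')=\mathcal A(t)\exp\Big(-i|\mathcal A(t)|^\alpha\int_t^{t'}|x|^{-b}\mathcal J^{-\alpha/2}\Big).
\end{equation}
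For our beams the phase in \eqref{profile} is a small power of $t$, so Gronwall's inequality is useless for \eqref{lin}. The next lemma replaces it.

\begin{lemma}\label{lem-lin}
Let $t_-$ be large and $1\leq\Theta\leq t_-^{C\eta}$. On an interval $I\subset[t_-,\infty)$, let $U$ be a sum of beams with disjoint supports. Assume that on the support of each beam
\[
|x|\geq t/10,\qquad|\nabla\varphi|\leq2,\qquad|\nabla^ka|\leq\Theta t^{-1-k}\quad(k\leq2),
\]
that $\Delta\varphi$ has Lipschitz constant at most $\Theta t^{-2}$, and that $\nabla\varphi-\mu x$ has Lipschitz constant at most $\mathcal L(t)\leq\Theta/t$. Here $\mu=0$ or $\mu=1/t$, depending on the beam. Then solutions to \eqref{lin} satisfy, for $t\leq t'$ in $I$ and with $C$ absolute,
\[
\|w(t)\|_{L^2}\lesssim\Theta^2(t')^{C\eta}\exp\Big(C\int_I\mathcal L\Big)\|w(t')\|_{L^2}.
\]
\end{lemma}

\begin{proof}
For each beam put
\[
z=(\alpha|x|^{-b})^{\frac12}(|a|^2+t^{-2})^{\frac{\alpha-2}4}a,\qquad \tilde w=e^{-i\varphi/2}w,\qquad f_1+if_2=\overline z\tilde w.
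\]
Summing over the beams, \eqref{lin} gives
\begin{equation}\label{L2der}
\frac d{dt}\|w\|_{L^2}^2=-2\sum\int f_1f_2\,dx+O(t^{-\alpha})\|w\|^2_{L^2}.
\end{equation}
The equations for $a$ and $\tilde w$ yield
\[
\partial_tf_1+\dive(f_1\nabla\varphi)=\gamma f_1-\Delta f_2+\ima\big(2\dive(\tilde w\nabla\overline z)-\tilde w\Delta\overline z\big),
\]
where
\[
\gamma=-\frac{b\,x\cdot\nabla\varphi}{2|x|^2}+\frac{2-\alpha}4\,\frac{|a|^2\Delta\varphi+2t^{-3}}{|a|^2+t^{-2}}\geq\Big(1-\frac\alpha2\Big)\mu-C\Big(\mathcal L+\frac\eta t\Big).
\]
The Lipschitz constant of $\gamma$ is $O(\Theta^Ct^{-2})$, and $|\nabla^kz|\lesssim\Theta^Ct^{-1/2-k}$ for $k\leq2$. We extend $\gamma$ and $\nabla\varphi-\mu x$ from the support to $\R^2$, keeping the lower bound and the Lipschitz bounds. Set
\[
\lambda=\frac{\eta^2}{\Theta^{2}t},\qquad g=(\lambda-\Delta)^{-1}f_1,\qquad Q=\langle g,f_1\rangle=\lambda\|g\|^2_{L^2}+\|\nabla g\|_{L^2}^2 ,
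\]
and $\mathsf w=\|w\|_{L^2(\supp a)}$. Then $Q\lesssim\Theta^4\mathsf w^2$ and $Q'=\frac\lambda t\|g\|_{L^2}^2+2\langle g,\partial_tf_1\rangle$. Integrating by parts in $\R^2$,
\begin{align*}
-2\langle g,\dive(f_1\nabla\varphi)\rangle&=-2\mu\lambda\|g\|_{L^2}^2+O(\mathcal LQ),\\
2\langle g,\gamma f_1\rangle&\geq2(\inf\gamma)Q-C\lambda^{-1/2}\|\nabla\gamma\|_{L^\infty}Q,\\
-2\langle g,\Delta f_2\rangle&=2\langle f_1,f_2\rangle-2\lambda\langle g,f_2\rangle=2\langle f_1,f_2\rangle+O(\eta t^{-1}Q^{1/2}\mathsf w).
\end{align*}
The terms containing $\nabla z$ and $\Delta z$ contribute $O(\Theta^Ct^{-3/2}Q^{1/2}\mathsf w)$. Moreover,
\[
\Big(\frac1t-2\mu\Big)\lambda\|g\|^2_{L^2}+(2-\alpha)\mu Q\geq\Big(\frac1t-\alpha\mu\Big)\lambda\|g\|^2_{L^2}\geq-\frac\eta tQ.
\]
The terms $2\langle f_1,f_2\rangle$ cancel those in \eqref{L2der}. Since the supports are disjoint, $\mathcal Q=\|w\|^2_{L^2}+\sum Q$ satisfies
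\[
\mathcal Q'\geq-C\big(\mathcal L+\eta t^{-1}+t^{-\alpha}+t^{-5/4}\big)\mathcal Q.
\]
Integration from $t$ to $t'$ finishes the proof.
\end{proof}

\section{A nonlinear lens}\label{S3}

\subsection{Parameters and statement}
Let $\kappa=\eta/10$ and $M_0=\lceil2/\kappa\rceil+2$, and fix an even integer $q>M_0$. Next take $B$ large and $\kappa'>0$ small, depending on these, and put $K=\lceil2/\kappa'\rceil$. The integer $n$ is large compared with all of them. Define
\begin{gather*}
t_n=e^{2^n},\qquad \ell_n=t_n^{(1-b-\kappa)/\alpha}=t_n^{1-\eta'},\qquad R=t_n^{\kappa'},\qquad\Omega=R^7,\\
m=2\lceil n^{3/4}\rceil,\qquad\eps=m^{-3/2},\qquad s_n=\exp(n^{4/5}).
\end{gather*}
Here $\eta\leq\eta'\leq1.1\eta$. We write $R_n,m_n,\eps_n$ when necessary. Note that $\sum\eps_n<\infty$.

A quantity is \emph{moderate} if it is at most $m^{Cm}$. Moderate quantities are $o(s_{n+1}-s_n)$, and $e^{Cs_{n+1}}=R^{o(1)}$. We write $X\la Y$ for $X\leq R^{o(1)}Y$.

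Given a point $x_n$ with $|x_n|\sim t_n$, a velocity $|v_n|\leq2$ and a rotation $O_n$, set
\[
\tau_n=\ell_n^\alpha|x_n|^b,\qquad\Lambda=t_n/\tau_n\sim t_n^\kappa,\qquad h=\tau_n/\ell_n^2\in[t_n^{-1},t_n^{-1+3\eta}].
\]
We choose $\kappa'$ so small that every power $R^C$ below, with $C$ depending only on $q$, is at most $\Lambda^{1/100}$. The change of variables
\begin{equation}\label{rescale}
t=t_n+\tau_ns,\quad x=x_n+v_n(t-t_n)+\ell_nO_nX,\quad u=\ell_n^{-1}e^{i(v_n\cdot x/2-|v_n|^2t/4)}\tilde u
\end{equation}
turns \eqref{INLS} into
\begin{equation}\label{scaled}
i\partial_s\tilde u+h\Delta\tilde u=cF(\tilde u),\qquad c=(|x|/|x_n|)^{-b}.
\end{equation}
On $\mathcal D=\{|s|,|X|\leq R^2\}$ we have $c=1+O(R^{-50})$ with all derivatives. Beams now have the form $ae^{i\varphi/2h}$, and labels are taken at $s=0$. Put
\[
\mu_G=\frac{t_n(\ell_n-\ell_{n-1})}{\ell_n(t_n-t_{n-1})}=1+o(1),\qquad\mu_L=\frac{t_n(\ell_{n+1}-\ell_n)}{\ell_n(t_{n+1}-t_n)}\sim t_n^{-\eta'}.
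\]
In the rest of this section, $x=X_1$ and $y=X_2-SX_1$ denote the \emph{coordinates with shear $S$}, where $1\leq S\leq s_n$. We write $\Sigma(r)=[-r,r]^2$.

\begin{definition}\label{def-flat}
A beam $G$ with $\varphi(0,X)=\mu_G|X|^2/2\Lambda$ is $(r,S)$-flat if its profile $\mathcal A$ at $s=-s_n$, in the coordinates with shear $S$, has the following properties.
\begin{itemize}
\item $|\mathcal A|=|g|$, where $\supp g\subset\Sigma(2)$, $|g|\leq2$, $g=1$ on $\Sigma(r)$ and $\|g\|_{C^K}\leq e^{s_n}$.
\item $\|\mathcal A\|_{C^2}\leq t_n^{4\eta}$, and $\mathcal A$ is within $R^{-9}$ of a constant in $C^K(\Sigma(r))$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop-lens}
Let $G$ be $(r,S)$-flat with $\frac12\leq r\leq1$. There are $O(1)$ \emph{incoming} beams on $s\leq-s_n$, of total mass $O(\eps)$, and $O(1)$ \emph{outgoing} beams on $s\geq s_n$. There is also a continuous function $\tilde U$ on $|s|\leq s_n$ which equals $G$ plus the incoming beams at $s=-s_n$, and the sum of the outgoing beams at $s=s_n$. They have the following properties.
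\begin{enumerate}
\item $\tilde U$ is $O(1)$, is supported in $\mathcal D$, and solves \eqref{scaled} with an error $O(ht_n^{C\eta})$. Its mass is that of $G$ up to $O(\eps)$.
\item The beams, including $G$, have disjoint supports. Their amplitudes at $|s|=s_n$ are $O(1)$ and have $C^2$ norm at most $t_n^{C\eta}$. Each phase is defined at $s=0$ on $|X|\leq R^2$. There $\nabla\varphi=\bk+O(R^{-50})$ for a constant $\bk$, $\Lambda\nabla^k\varphi=O(1)$ for $k\geq3$, and the eigenvalues of $\Lambda\nabla^2\varphi$ lie in $[\mu_L,3m^2]$. For incoming beams they are at most $2/3$.
\item One outgoing beam $L$ has phase $\bk_L\cdot X+\mu_L|X|^2/2\Lambda$ at $s=0$, with $|\bk_L|\leq1$. In coordinates with a shear $S'$, where $S'-S\geq1$ is moderate, its profile at $s=s_n$ is constant on $\Sigma(r-10\eps)$, has $C^2$ norm at most $R^C$, and has modulus $|g'|$. Here $\supp g'\subset\Sigma(1)$, $|g'|\leq2$, $g'=1$ on $\Sigma(r-10\eps)$, and $\|g'\|_{C^K}\leq\exp(s_n+m^{Cm})$.
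\item For incoming beams, $R^{-1}\leq|\bk|\leq R^2$, and $\bk$ is parallel to $(0,1)$ or to $(1,S)$ up to an angle $O(R^{-9})$. For outgoing beams other than $L$, the same holds for $\bk-\bk_L$, with $S'$ in place of $S$.
\end{enumerate}
\end{proposition}

The proof occupies the rest of the section. It uses a moderate number $T=m^{C_0m}$, with $C_0$ fixed in Lemma \ref{lem-model}, and
\[
k_0=\frac1{m^{6}T},\quad T_1=\frac{m^{10}}{k_0},\quad\xi_0=-T_1,\quad\xi_2=T_1^3,\quad\xi_1=\xi_2-\frac{m\xi_2}R,\quad\xi_3=\xi_2+\frac{m\xi_2}R,\quad V=\xi_2^{-3}.
\]

\subsection{Velocities and phases}
Let $(e_1,\dots,e_q)=(2,-2,\dots,2,-2,3,-2)$, so that $\sum e_i=1$. Fix distinct nonzero $\lambda_1,\dots,\lambda_q\in[-1,1]$ with
\[
\sum e_i\lambda_i=\sum e_i\lambda_i^2=0,\qquad\max\lambda_i>0.
\]
To find them, choose $\lambda_3,\dots,\lambda_q$ generically, solve for $\lambda_1-\lambda_2$ and then for $\lambda_1+\lambda_2$, and multiply by a constant. Fix $c_0\in(0,1)$ such that no $c_0\lambda_i$ equals a $\lambda_j$.

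The waves are a \emph{front}, indexed by $*$, and \emph{streams}, indexed by
\[
J=\{G,L,Z_1,Z_2,Z_3\}\cup\{(l,i):1\leq l\leq3,\ 1\leq i\leq q\},\qquad\text{where }(3,q):=L.
\]
Let $[j]$ be the basis vectors of $\mathbb Z^{J\cup\{*\}}$. Let $\Gamma$ be the lattice generated by
\[
\gamma^l=m^l([G]-[L])+\sum_ie_i[l,i]-[Z_l]\quad(l=1,2),\qquad\gamma^3=\sum_ie_i[3,i]-[Z_3].
\]
The entries of each $\gamma\in\Gamma$ have sum zero. A vector $\nu$ with $\sum\nu_j=1$ is called \emph{resonant} if $\nu\in[j]+\Gamma$ for some $j\in J\cup\{*\}$. These cosets are distinct.

\begin{lemma}\label{lem-vel}
There are velocities $\bk_j=(0,k_j)$, $j\in J$, and $\bk_*=(V,k_*)$, with $k_G=0$, $k_*=SV+O(R^{-10})$ and, up to factors $1+o(1)$,
\begin{gather*}
k_L=-m^{-9}k_0,\qquad k_{Z_1}=m^{-6}k_0,\qquad k_{Z_2}=2m^{-6}k_0,\qquad k_{1,i}=k_0\lambda_i,\qquad k_{2,i}=c_0k_0\lambda_i,\\
k_{Z_3}=-R\lambda_q,\qquad k_{3,i}=R(\lambda_i-\lambda_q)\quad(i<q),
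\end{gather*}
such that $\sum\gamma_jk_j=\sum\gamma_jk_j^2=0$ for all $\gamma\in\Gamma$, and
\begin{equation}\label{dioph}
\Big|\big|\sum\nu_j\bk_j\big|^2-\sum\nu_j|\bk_j|^2\Big|\geq R^{-C}
\end{equation}
for all non-resonant $\nu$ with $\sum\nu_j=1$ and $|\nu|\leq(\log t_n)^2$. The constant $C$ depends only on $q$.
\end{lemma}

The proof is in the Appendix. We call $Z_3$ and $(3,i)$, $i<q$, the \emph{fast} streams. The others are \emph{slow}.

\begin{lemma}\label{lem-phase}
Let $\mu_*=\frac12$, $\mu_{Z_l}=\frac12+m^l(\mu_G-\mu_L)$ for $l=1,2$, and $\mu_j=\mu_L$ for fast streams. There are solutions $\varphi_j$ to $\partial_s\varphi+\frac12|\nabla\varphi|^2=0$ such that $h^{-1}\gamma^l\cdot\varphi=O(R^{-50})$ on $\mathcal D$ with all derivatives. For $j=(l,i)$ with $l=1,2$,
\[
\varphi_j(0,X)=\bk_j\cdot X+\sum_{k=2}^{M_0}\Lambda^{1-k}p_{j,k}(X),
\]
where $p_{j,k}$ is a homogeneous polynomial of degree $k$ with moderate coefficients and $\nabla^2p_{j,2}=\frac12I+o(1)$. For all other $j$, $\varphi_j(0,X)=\bk_j\cdot X+\mu_j|X|^2/2\Lambda$.
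\end{lemma}

\begin{proof}
The quadratic phases are
\[
\varphi_j=\bk_j\cdot X-\frac{|\bk_j|^2s}2+\frac{\mu_j|X-s\bk_j|^2}{2(\Lambda+\mu_js)}.
\]
Hence $\gamma^3\cdot\varphi=0$. For $l=1,2$, consider the rescaled solutions $\Phi_j(s,X)=\Lambda^{-1}\varphi_j(\Lambda s,\Lambda X)$. For $k\geq2$, the Taylor term of degree $k$ of $\Phi_j$ at the origin is $p_{j,k}(X-s\bk_j)$ plus a polynomial determined by the lower terms. We make $\gamma^l\cdot\Phi$ vanish to order $M_0+1$. Its terms of degree at most one vanish by Lemma \ref{lem-vel}.

In degree two, take $p_{j,2}=\frac14|X|^2+\frac12\mu_j'X_2^2$ for $j=(l,i)$. Since $\sum\gamma^l_j|X-s\bk_j|^2=0$, and since the numbers $\gamma_j^l(\mu_j-\frac12)$, $j\in\{G,L,Z_l\}$, have sum zero, the condition is
\[
\sum_ie_i\mu'_{l,i}(X_2-sk_{l,i})^2=-\sum_{j\in\{G,L,Z_l\}}\gamma^l_j(\mu_j-\tfrac12)(X_2-sk_j)^2.
\]
As a form in $(X_2,k_0s)$, the right side has coefficients $O(m^2m^{-6})$. So there is a solution with $\mu'_{l,i}=O(m^{-4})$.

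For $k<q$, Vandermonde's determinant shows that every homogeneous polynomial of degree $k$ in $(s,X)$ equals $\sum_ip_i(X_1,X_2-sk_{l,i})$ for suitable homogeneous $p_i$, with moderate bounds. This removes the degrees $3,\dots,M_0$ one after the other. On $\mathcal D$ the remainder is $\la h^{-1}\Lambda(R^2/\Lambda)^{M_0+1}\leq t_n^{-1/2}$, and so are its derivatives.
\end{proof}

The functions
\[
\xi=\frac{s-x/V}{1+s/2\Lambda},\qquad\zeta=\frac{y-(k_*-SV)s}{1+s/2\Lambda}
\]
are constant along the rays of the front. We detune the resonances by multiples of $\Omega\xi$. Let $\varpi_j$ be constant along the rays of $\varphi_j$, with initial values
\[
\varpi_{l,2}=\frac{\sqrt l\,X_2}{2(k_{l,2}-k_{l,1})},\qquad\varpi_{l,1}=\varpi_{l,2}-\frac{\sqrt l\,X_1}{2V}\qquad(l=1,2,3),
\]
and $\varpi_j=0$ for the other indices. The total phases $\theta_j=\varphi_j/2h+\Omega\varpi_j$ satisfy
\begin{equation}\label{detune}
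\gamma^l\cdot\theta=\sqrt l\,\Omega\xi+O(R^{-50})
\end{equation}
on $\mathcal D$, with all derivatives. We extend $\Omega(\gamma^l)=\sqrt l\,\Omega$ additively to $\Gamma$. By Liouville's inequality, $|\Omega(\gamma)|\gtrsim\Omega|\gamma|^{-3}$ for $\gamma\neq0$.

\subsection{The resonant system}
Write $F(\sum a_je^{i\vartheta_j})=\sum_\nu F_\nu(a)e^{i\nu\cdot\vartheta}$, where $j$ runs over $J\cup\{*\}$ and $\sum\nu_j=1$. The resonant system is
\begin{equation}\label{RS}
i\big(\partial_s+\nabla\varphi_j\cdot\nabla+\tfrac12\Delta\varphi_j\big)a_j=cN_j,\qquad N_j=\sum_{\gamma\in\Gamma}F_{[j]+\gamma}(a)e^{i\gamma\cdot\theta}.
\end{equation}
Precisely, $N_j$ is the average of $F(\sum a_ie^{i\vartheta_i})e^{-i\vartheta_j}$ over $\vartheta\in\theta+\Gamma^\perp$, where $\Gamma^\perp$ is the annihilator of $\Gamma$ in the torus. We use four properties.

(N1) $N_j$ is a $C^2$ function of $a$ and of the three numbers $\gamma^l\cdot\theta$. The sum $\sum\overline a_jN_j$ is real, so \eqref{RS} conserves the total mass. Since $\gamma_*=0$ on $\Gamma$, the product $\overline a_*N_*$ is real, and $N_j$ for $j\in J$ depends on $a_*$ only through $|a_*|$. In particular, $(1+s/2\Lambda)|a_*|$ is a function of $(\xi,\zeta)$ which we may prescribe.

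(N2) Where only one stream $a_j$ is nonzero, $N_i=0$ for the other streams and $N_j=\omega(|a_j|,|a_*|)a_j$. The function $\omega$ is real and homogeneous of degree $\alpha$, with $\omega(1,0)=1$. For $a_j\neq0$ it is $C^2$, and it is smooth if also $|a_j|\neq|a_*|$. We call the resulting equation for $a_j$ the \emph{one-stream equation}.

(N3) Let $p=\alpha+2$ and $\rho_j=|a_j|^2$. Suppose that $\sum_J|a_j|\leq|a_*|/2$. Since $F=\partial_{\overline z}(\frac2p|z|^p)$, the binomial series gives $N_j=\partial_{\overline a_j}\sum_\Gamma P_\gamma(|a_*|;a)e^{i\gamma\cdot\theta}$ for $j\in J$, where
\begin{equation}\label{Pgamma}
P_\gamma(\mathcal B;a)=\frac2p\sum_{k\geq0}\binom{p/2}k^2\mathcal B^{p-2k}\Big[\big|\sum_Ja_je^{i\vartheta_j}\big|^{2k}\Big]_\gamma
\end{equation}
and $[\,\cdot\,]_\gamma$ is a Fourier coefficient. This coefficient vanishes if $2k<\sum|\gamma_j|$. Otherwise it is $a^\gamma$ times a nonzero polynomial in $\rho$ with non-negative integer coefficients. In $a^\gamma=\prod a_j^{\gamma_j}$, a negative power means a power of the conjugate.

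(N4) If $j\notin\{Z_1,Z_2,Z_3\}$, then $\gamma_j\neq\pm1$ for all $\gamma\in\Gamma$. So $N_j=O(|a_j|)$ in both cases above, and the support of $a_j$ is transported along its rays.

\begin{lemma}\label{lem-wkb}
Let $a=O(1)$ solve \eqref{RS} for $|s|\leq s_n$, with support in $\mathcal D$ and $\|a(s)\|_{C^2}\leq t_n^{C\eta}$. Assume that near each point, either at most one stream is nonzero, or $|a_*|\geq1$ and $\sum_J|a_j|\leq|a_*|/2$. Then there is $W=O(ht_n^{C\eta})$, vanishing where at most one wave is nonzero, such that $\sum a_je^{i\theta_j}+W$ solves \eqref{scaled} with an error $O(ht_n^{C\eta})$.
\end{lemma}

\begin{proof}
Put $\delta_\nu=|\sum\nu_j\nabla\varphi_j|^2-\sum\nu_j|\nabla\varphi_j|^2$. With $\varphi_\nu=\nu\cdot\varphi$,
\[
e^{-i\varphi_\nu/2h}(i\partial_s+h\Delta)(we^{i\varphi_\nu/2h})=-\frac{\delta_\nu}{4h}w+i\big(\partial_s+\nabla\varphi_\nu\cdot\nabla+\tfrac12\Delta\varphi_\nu\big)w+h\Delta w.
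\]
Thus \eqref{RS} cancels the resonant terms of the nonlinearity, up to the terms $h\Delta(a_je^{i\Omega\varpi_j})$. Let $\mathcal N_1$ be the set of non-resonant $\nu$ with $|\nu|\leq(\log t_n)^2$. Let $\mathcal N_2$ be the set of $\nu=k[j]+(1-k)[*]$ with $j\in J$ and $k\neq0,1$. On $\mathcal N_1$ we have $|\delta_\nu|\gtrsim R^{-C}$ by \eqref{dioph} and the choice of $\kappa'$. On $\mathcal N_2$ we have $\delta_\nu=k(k-1)|\nabla\varphi_j-\nabla\varphi_*|^2\gtrsim k^2V^2$. In both cases the derivatives of $\delta_\nu$ are $O(|\delta_\nu|)$. Set
\[
W=-4hc\sum_{\mathcal N_1\cup\mathcal N_2}\delta_\nu^{-1}F_\nu(a)e^{i\nu\cdot\theta}.
\]
This cancels the terms with $\nu\in\mathcal N_1\cup\mathcal N_2$. Both $W$ and the new errors are bounded by
\[
hR^C\sum_\nu|\delta_\nu|^{-1}\big(|\nu|^2|F_\nu|+|\nu||\nabla_{s,X}F_\nu|+|\nabla^2_XF_\nu|\big)\lesssim ht_n^{C\eta}.
\]
Indeed, $\mathcal N_1$ has $R^{o(1)}$ elements, and on $\mathcal N_2$ we use the Cauchy-Schwarz and Bessel inequalities with $F\in C^2$. The remaining $F_\nu$ vanish in the first case of the hypothesis. In the second case they decay exponentially in $|\nu|$, so their sum is $O(h)$. Finally, adding $W$ changes the nonlinearity by $O(|W|)$.
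\end{proof}

\subsection{The front and the averaged system}
Fix a smooth $\chi$ with $\chi=0$ on $(-\infty,0]$, $\chi=1$ on $[1,\infty)$ and $\chi'>0$ on $(0,1)$. The \emph{controls} are smooth functions $d_0$ (real) and $d_1,d_2,d_3$ of $(\xi,\zeta)$, bounded by $1/20$ and supported in $0\leq\xi\leq\xi_3$. The derivatives of $d_0,d_1,d_2$ will be moderate, and $d_3$ will be zero or a fixed small multiple of $\chi'(R^2(\xi-\xi_2))$. They drive the three reactions
\[
\beta^1=\gamma^1,\qquad\beta^2=\gamma^2-m\gamma^1,\qquad\beta^3=\gamma^3,
\]
all of which have size $O(m)$. Define $\sigma(\xi,\zeta)$ by Kepler's equation
\[
\sigma+d\sin\sigma=\Omega^2\xi,\qquad d=d_0+2\rea\sum_{l=1}^3d_le^{-i\Omega(\beta^l)\xi}.
\]
We prescribe
\[
(1+s/2\Lambda)|a_*|=B\chi(\xi-\xi_0+2)\chi(\xi_3+2-\xi)\chi(m^2\xi_2+1-|\zeta|)\big(2+\chi(\xi-\xi_0+1)\chi(\xi_3+1-\xi)\cos\sigma\big).
\]
The front has mass $O(Vm^2\xi_2^2)=O(\eps)$. On the \emph{plateau} $\{\xi_0\leq\xi\leq\xi_3,\ |\zeta|\leq m^2\xi_2\}$ the right side is $B(2+\cos\sigma)$. Since $B$ is large, (N3) applies there as long as $|a_j|\leq3$ for $j\in J$.

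On the plateau we use $(\xi,x,y)$ as coordinates, with $\xi$ as time, and $C^k$ norms refer to $(x,y)$. We also remove the common factor $e^{-ix/V}$ from all streams, without changing notation. With $D_j=\partial_\xi+k_j\partial_y$, \eqref{RS} and \eqref{detune} give
\begin{equation}\label{RS2}
D_ja_j=-i\partial_{\overline a_j}\sum_\Gamma P_\gamma\big(B(2+\cos\sigma(\xi,y));a\big)e^{i\Omega(\gamma)\xi}+\mathbf r_j\cdot\nabla a_j+r_j(a),\qquad j\in J.
\end{equation}
The real vector fields $\mathbf r_j$ and the functions $r_j$ are $O(R^{-9})$, together with their derivatives in $(x,y,a)$. All the rapid oscillation is in $\xi$, so these derivatives cost no power of $\Omega$.

Let $\langle\cdot\rangle$ denote the mean over $\sigma\in[0,2\pi]$, with $P_\gamma$ evaluated at $\mathcal B=B(2+\cos\sigma)$. The \emph{averaged system} is
\begin{equation}\label{AV}
D_ja_j=-i\partial_{\overline a_j}H,\qquad H=H_0+d_0\tilde H_0+2\rea\sum_{l=1}^3d_lH_l,
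\end{equation}
where $H_0=\langle P_0\rangle$, $\tilde H_0=\langle P_0\cos\sigma\rangle$, $H_l=\langle P_{\beta^l}\cos\sigma\rangle$ and $d_l=d_l(\xi,y)$. Here $x$ is only a parameter. The functions $H_0$ and $\tilde H_0$ depend only on $\rho$. For $|a_j|\leq3$, \eqref{Pgamma} shows that
\begin{equation}\label{H0}
\partial_{\rho_j}^2H_0=2c_1B^{p-4}(1+O(B^{-2})),\qquad\partial_{\rho_j}\tilde H_0\gtrsim1,
\end{equation}
with $c_1>0$, where the $O(B^{-2})$ bound also holds for derivatives. Since $3<p<4$, we have $\langle(2+\cos\sigma)^{p-2k}\cos\sigma\rangle<0$ for $k\geq2$, and no binomial coefficient in \eqref{Pgamma} vanishes. Therefore
\begin{equation}\label{Hl}
H_l=-a^{\beta^l}Q_l(\rho),\qquad Q_l\geq e^{-Cm},
\end{equation}
where $Q_l$ is a power series with non-negative coefficients whose derivatives of any fixed order are $O(e^{Cm})$.

\begin{lemma}\label{lem-aver}
Let $\hat a$ solve \eqref{AV} on a subinterval of $[\xi_0,\xi_3]$, with $|\hat a_j|\leq5/2$. Let $a$ be the solution to \eqref{RS2}. Suppose that both initial data are $\la1$ in $C^K$ and that they differ by $\la R^{-5}$ in $C^{K-1}$. Then $a$ exists on the whole interval, $|a_j|\leq3$, and
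\begin{equation}\label{tame}
\|a\|_{C^K}\leq\exp(m^{Cm})(1+\|a_{\rm initial}\|_{C^K}),\qquad\|a-\hat a\|_{C^{K-1}}\la R^{-5}.
\end{equation}
The solutions to the two linearized systems with a common datum $\dot a$ differ by $\la R^{-5}\|\dot a\|_{C^{k+1}}$ in $C^k$, for $k\leq K-1$.
\end{lemma}

\begin{proof}
While $|a_j|\leq3$, the nonlinearities have Lipschitz constant $O(1)$ and moderate derivatives in $(x,y)$, and the interval has moderate length. Moser's and Gronwall's inequalities give the first bound, for both systems.

For fixed $d$, the mean of a function $f(\sigma)$ with respect to $\sigma+d\sin\sigma$ is $\langle(1+d\cos\sigma)f\rangle$. Take a primitive in the variable $\Omega^2\xi$. Then take primitives of the remaining nonconstant exponentials $e^{i\Omega(\gamma)\xi}$, whose coefficients decay exponentially in $|\gamma|$. In this way the main term of \eqref{RS2} becomes
\[
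-i\partial_{\overline a_j}H+\partial_\xi\Psi_j(\xi,y,a)+\Psi_j'(\xi,y,a),
\]
with $|\Psi_j|\la\Omega^{-1}$ and $|\Psi_j'|\la R^2\Omega^{-1}=R^{-5}$, and the same bounds for derivatives in $(y,a)$. Since $D_ja_i=D_ia_i+O(R)\partial_ya_i$, the functions $a_j-\Psi_j(\xi,y,a)$ solve \eqref{AV} with an error $\la R^{-5}$ in $C^{K-1}$. Gronwall's inequality gives the second bound, and $|a_j|\leq3$ follows by continuity. Differentiating the same identity with respect to the data proves the last statement.
\end{proof}

\subsection{Transfer of mass}
Let $0\leq\psi_k\leq1$ be cutoffs on $\R$, equal to $1$ on $|y|\leq r-(2k+1)\eps$ and to $0$ on $|y|\geq r-2k\eps$, with $i$-th derivatives $O(\eps^{-i})$. Let $\psi$ be a fixed cutoff on $\R^2$, equal to $1$ on $\Sigma(2)$ and supported in $\Sigma(3)$.

The fast streams are ignored for $\xi<\xi_1$. At $\xi=\xi_1$ they are inserted with the values
\begin{equation}\label{insert}
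a_{3,i}=\sqrt\eps\,\psi(x,y_{3,i})\quad(i<q),\qquad a_{Z_3}=f(x,y_{Z_3}),\qquad y_j:=y-k_L\xi_2-k_j(\xi_1-\xi_2),
\end{equation}
where $f$ will be chosen later. They are then inside the plateau but far from each other and from the slow streams, and they all meet $L$ at $\xi=\xi_2$. When we say that $a_L$ has some property on a square, we use the coordinates $(x,y-k_L\xi)$.

\begin{lemma}\label{lem-model}
Let $d_3=0$ and $f=0$. There are controls $d_0,d_1,d_2$ and a solution $a^\circ$ to \eqref{AV} on $[\xi_0,\xi_3]$ such that:
\begin{enumerate}
\item at $\xi_0$ we have $a^\circ_G=g$ and $a^\circ_{Z_1}=a^\circ_{Z_2}=0$, and every other slow stream has modulus at most $\sqrt\eps\,\psi_1(x)\psi_1(y-k_j\xi_0)$;
\item $|a^\circ_G|\leq2$, $|a^\circ_j|\leq3/2$ for $j\neq G$, and $\|a^\circ\|_{C^K}\leq\exp(s_n+m^{Cm})$;
\item at $\xi_3$, $a^\circ_L$ is a constant of modulus one on $\Sigma(r-8\eps)$.
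\end{enumerate}
\end{lemma}

\begin{proof}
Among the slow streams, the one with the largest velocity is some $(1,i)$. We call it the \emph{gate} and denote it by $o$. At $\xi=0$, give $L$ and the streams $(1,i)$, $(2,i)$ the value $\sqrt\eps\,\psi_1(x)\psi_1(y)$, except that the gate is further multiplied by
\[
\chi\big((y-Y(x))/\delta\big),\qquad Y=2-4\psi_2,\qquad\delta=e^{-T_1}.
\]
For $\xi\leq0$ the controls vanish, so the moduli are transported and the arguments obey
\begin{equation}\label{args}
D_j\arg a_j=-\partial_{\rho_j}H_0(\rho).
\end{equation}
We solve \eqref{args} forward from $\xi_0$ for $G$ and backward from $0$ for the other streams. This gives (1).

\emph{Step 1. The columns $|x|\leq r-5\eps$.} Here the gate is not cut, and the data at $\xi=0$ on $|y|\leq r$ do not depend on $x$. For $0\leq\xi\leq2T$ set
\begin{gather*}
A_1=m^{-1}\chi(\xi/T)\psi_2(y-k_{Z_1}\xi),\qquad A_2=m^{-1}(1-\eps-m^{-1})^{1/2}\chi(\xi/T-1)\psi_3(y-k_{Z_2}\xi),\\
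I_2=D_{Z_2}(A_2^2),\qquad I_1=D_{Z_1}(A_1^2)+mI_2.
\end{gather*}
Define the moduli by $D_j\rho_j=-\beta^1_jI_1-\beta^2_jI_2$ and the arguments by \eqref{args}, starting from $0$ for $Z_1$ and $Z_2$. Then $\rho_{Z_l}=A_l^2$. The slow streams move by $O(k_0T)=O(\eps^4)$ during this time. Hence, on $|y|\leq r-\frac72\eps$,
\[
\rho_L=\eps+mA_1^2+m^2A_2^2+O(\eps^3),\qquad\rho_G=1+\eps-\rho_L+O(\eps^3),\qquad\rho_{l,i}=\eps+O(m^{-2})\quad(l=1,2).
\]
All of these are at least $\eps/2$. At $\xi=2T$ we have exactly $\rho_L=1$ on $\Sigma(r-8\eps)$.

We now define the controls by
\begin{equation}\label{feedback}
d_lH_l=\tfrac i2I_l,\qquad l=1,2.
\end{equation}
The monomial in $H_l$ contains $A_l$ to the first power, and $A_1=1/m$ on $\supp I_2$. So $I_l/A_l$ is smooth, and the other factors of the monomial are bounded below on $\supp I_l$. By \eqref{Hl}, $d_l$ is smooth with moderate derivatives, and $|d_l|\leq m^{Cm}/T$ with $C$ independent of $C_0$. We take $C_0$ larger than all such constants $C$. Since $d_lH_l$ is purely imaginary,
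\[
-i\partial_{\overline a_j}\big(2\rea d_lH_l\big)=-\frac{\beta^l_jI_l}{2\rho_j}a_j,
\]
where the quotient extends smoothly across $A_l=0$. Thus we have a solution to \eqref{AV}. We call it the \emph{reference solution}.

\emph{Step 2. The other columns.} The same controls act here, and we only need to bound the solution. Since $|\beta_o^1|,|\beta_o^2|\geq2$, both reactions are switched off where the gate vanishes, and the moduli are then transported. This settles $|x|\geq r-4\eps$.

In the remaining columns, consider the strip $Y\leq y-k_o\xi\leq Y+\delta$ within $|y|\leq r$. The strip moves faster than all other slow streams. So ahead of it the solution is the reference solution, and behind it the gate vanishes. Every other stream spends a time $O(\delta/k_0)$ in the strip, and stays within $O(\delta/k_0)$ of its reference value there, as long as $|a_o|\leq3$. Since $\delta k_0^{-1}e^{CT}=o(1)$, it suffices to prove $|a_o|\leq1$ for the ordinary differential equation along a line $y-k_o\xi=\text{const}$, with all the other streams frozen at their reference values.

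We may assume that the line meets $\supp d_1\cup\supp d_2$. Let $\rho$ denote the reference moduli along it. Then $\rho_o=\eps+O(m^{-2})$ has variation $O(m^{-2})$, and the others have variation $O(1)$. Remove the reference argument from $a_o$ and call the result $z$. Then $iz'=\partial_{\overline z}(\mathcal K_0+\mathcal K_1)$. Here $\mathcal K_0$ is $H_0$ minus its first order Taylor polynomial in $|z|^2$ at $\rho_o$. By \eqref{H0},
\[
\mathcal K_0=c_1B^{p-4}\big((|z|^2-\rho_o)^2+O(B^{-2})\big),
\]
with an error which is $O(B^{-2})$ in $C^1$ as a function of $(|z|^2,\rho)$. By \eqref{feedback},
\[
\mathcal K_1=\sum_{l=1,2}\rea\Big(iI_l\,(z/\sqrt{\rho_o})^{\beta_o^l}\,\frac{Q_l|_{\rho_o=|z|^2}}{Q_l}\Big).
\]
For $|z|\leq1$ we have $|\mathcal K_1|+T|\partial_\xi\mathcal K_1|\leq m^{Cm}/T=o(1)$. The total derivative of $\mathcal K_0+\mathcal K_1$ equals its partial derivative in $\xi$. Integrating over $[0,2T]$ from $|z|^2\leq\eps$, we obtain
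\[
(|z|^2-\rho_o)^2\leq CB^{-2}+o(1)<\tfrac14,
\]
with $C$ independent of $B$. So $|z|<1$ throughout. For $\xi\geq2T$ all moduli are transported. This proves the pointwise bounds in (2), and the $C^K$ bound follows as in \eqref{tame}.

\emph{Step 3. The final phase.} First let $d_0=0$. For $|x|\leq r-5\eps$, the only modulus which depends on $x$ is $\rho_G=|g|^2$ in $|y|>r$. A characteristic of $L$ starting in $\Sigma(r-8\eps)$ needs a time at least $\eps m^9/k_0$ to reach that region. The other slow streams have left $G$ and $L$ by the much smaller time $Cm^6/k_0$. Hence, by \eqref{args}, the argument of $a_L$ at $\xi_3$ on this square is $\vartheta_1(x)+\vartheta_2(y-k_L\xi_3)$, where
\[
\vartheta_1(x)=-\frac1{|k_L|}\int_{y<-r}\Big[\partial_{\rho_L}H_0\Big]^{\rho_L=1,\ \rho_G=|g(x,y)|^2}_{\rho_L=1,\ \rho_G=0}\,dy.
\]
The system \eqref{AV} is invariant under $a_j\mapsto e^{i\vartheta_j(x)}a_j$ if $\vartheta(x)\in\Gamma^\perp$. We remove $\vartheta_1$ by such a rotation, involving only $L$ and the $Z_l$. The function $\vartheta_2$ has oscillation $O(T_1)$ and moderate derivatives. By \eqref{H0}, we can make it constant with a control $d_0$ of size $O(T_1/\xi_2)$, equal to a bump function in $\xi_2/4\leq\xi\leq\xi_2/2$ times a function of $y-k_L\xi$. Neither operation changes any modulus.
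\end{proof}

\subsection{Proof of Proposition \ref{prop-lens}}
The remaining difficulty is that the profile of $L$ must be exactly flat. Any defect would be amplified by \eqref{profile} before the next collision. We remove the defect with the free function $f$.

\emph{Step 1. Crossing the edges of the front.} Solve the one-stream equation for $G$ with profile $1$ at $s=-s_n$, and for $L$ with profile $1$ at $s=s_n$. We claim that at $\xi=\xi_0$ and $\xi=\xi_3$ respectively, after removal of $e^{-ix/V}$, the solution is within $O(R^{-8})$ of a constant of modulus one in $C^K(\Sigma(3))$.

Its modulus is $(1+\mu_js/\Lambda)^{-1}$, and its argument is, up to sign, the integral of $c\,\omega(|a_j|,|a_*|)$ along the ray. The ratio $|a_*|/|a_j|$ crosses $[\frac12,2]$ once, with a derivative bounded away from zero. Use this ratio as the variable of integration there, and $\xi$ elsewhere. It follows that the integral is smooth in $(x,y)$, with all derivatives $\la1$. If $c$ is replaced by $1$ and $\Lambda$ by $\infty$, the argument becomes $-x/V$ plus a constant, and this replacement costs $\la R^{-50}$. Interpolation proves the claim.

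\emph{Step 2. The interval $[\xi_0,\xi_1]$.} Continue the given beam $G$ to $\xi_0$ by the one-stream equation. By gauge invariance, Step 1 and Definition \ref{def-flat}, we may assume that $a_G(\xi_0)=\tilde g\,e^{i\vartheta}$. Here $\|\tilde g\|_{C^K}\lesssim e^{s_n}$, $\|\tilde g-g\|_{C^{K-1}}\la R^{-8}$, and $\vartheta$ is real and vanishes on $\Sigma(r-\eps/2)$. Take the controls of Lemma \ref{lem-model}. Solve \eqref{RS2} with the datum $\tilde g$ for $G$ and $a^\circ(\xi_0)$ for the other slow streams. Lemma \ref{lem-aver} applies.

In the absence of fast streams, a term with $\gamma\neq0$ contains all the streams $(1,i)$ or all the streams $(2,i)$, each at least quadratically. By (N4) it is supported in $|\xi|\leq C/k_0$, $|y|\leq C$. This has two consequences. First, every slow stream, including $Z_1$ and $Z_2$, is supported in $|x|\leq3$, $|y-k_j\xi|\leq C$. So the slow streams are disjoint for $|\xi|\geq T_1$. Second, if $\gamma_G\neq0$, then the term also contains $a_L$ at least quadratically, and so it is supported in $(x,y)\in\Sigma(r-\eps)$. Therefore, multiplying $a_G$ by $e^{i\vartheta}$, transported along its rays, gives again a solution. It has the correct datum and the same other components.

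\emph{Step 3. The interval $[\xi_1,\xi_3]$.} Switch on $d_3$ and insert \eqref{insert}, where $\supp f\subset\Sigma(1)$ and
\begin{equation}\label{fclass}
\|f\|_{C^{K-1}}\la R^{-2},\qquad\|f\|_{C^K}\leq1.
\end{equation}
Let $\Phi(f)=a_L(\xi_3)$, let $z_0$ be the constant in Lemma \ref{lem-model}(3), and let $\Sigma_0=\Sigma(r-8\eps)$. We claim that there is a real-linear isomorphism $\mathcal M$ of $\mathbb C$, with $\|\mathcal M^{-1}\|\la1$, such that for $k\leq K-1$
\begin{equation}\label{Phi}
\|\Phi(0)-z_0\|_{C^{K-1}(\Sigma_0)}\la R^{-4},\qquad\|\Phi'(f)\dot f-R^{-2}\mathcal M\dot f\|_{C^k(\Sigma_0)}\la R^{-3}\|\dot f\|_{C^{k+1}}.
\end{equation}

By Lemma \ref{lem-aver} it is enough to prove this for \eqref{AV}, with the slow data $a^\circ(\xi_1)$. The interval has length $\la R^{-1}$, and $\int|d_3|d\xi\sim R^{-2}$. Hence $a_{Z_3}\la R^{-2}$ in $C^{K-1}$. The other equations contain $Z_3$ only through $|a_{Z_3}|^2$ and through $d_3a_{Z_3}$ and its conjugate. So the other components differ from $a^\circ$ by $\la R^{-4}$, which is the first estimate.

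In the linearized system, $\dot a_{Z_3}$ is the free transport of $\dot f$, up to $\la R^{-1}\|\dot f\|_{C^k}$. It moves by $O(R^{-1})$ while $d_3\neq0$. The variations of the other components are $\la R^{-2}\|\dot f\|_{C^k}$. Their effect on $L$, and the effect of the variation of $|a_{Z_3}|^2$, are thus $\la R^{-3}\|\dot f\|_{C^k}$. There remains the term containing $d_3\dot a_{Z_3}$. On $\Sigma_0$, while $d_3\neq0$, we have $a_L=z_0$ and $a_{3,i}=\sqrt\eps$ for $i<q$, up to $\la R^{-1}$, and the other slow streams vanish. Since $\beta^3_L=-2$ and $\beta^3_{Z_3}=-1$, the second estimate follows with
\[
\mathcal M\dot f=-2iz_0\big(w+(\partial_{\rho_L}\log Q_3)\rea w\big),\qquad w=c_2\overline{\dot f},
\]
where $c_2$ is a constant with $|c_2|^{-1}\la1$. This map is invertible because $\partial_{\rho_L}Q_3\geq0$.

\emph{Step 4. Flattening.} By Step 1 there is a function $\Phi_*=z_0+O(R^{-8})$ in $C^K(\Sigma(3))$ which the one-stream equation carries from $\xi_3$ to a constant profile of modulus one at $s=s_n$. Let $\Sigma_i=\Sigma(r-8\eps-i\eps/K)$. Let $\chi_i$ be a cutoff equal to $1$ on $\Sigma_{i+1}$ and supported in $\Sigma_i$, and let $\mathcal S$ be mollification at scale $R^{-1}$. Define
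\[
f_0=0,\qquad E_i=\Phi(f_i)-\Phi_*,\qquad f_{i+1}=f_i-R^2\mathcal M^{-1}\mathcal S(\chi_iE_i).
\]
We claim that $\|E_i\|_{C^{K-1-i}(\Sigma_i)}\la R^{-4-i}$ for $i\leq K-1$. If this holds for $i$, then $f_{i+1}-f_i$ is $\la R^{-2-i}$ in $C^{K-1-i}$, $\la R^{-2}$ in $C^{K-1}$, and $\la R^{-1}$ in $C^K$. So \eqref{fclass} persists. The bound for $i+1$ follows from \eqref{Phi} and $\|1-\mathcal S\|_{C^{k+1}\to C^k}\lesssim R^{-1}$. With $f=f_{K-1}$ we get
\begin{equation}\label{flat}
|a_L(\xi_3)-\Phi_*|\leq R^{-K}\leq h^2\quad\text{on }\Sigma(r-9\eps).
\end{equation}

\emph{Step 5. Conclusion.} Extend each stream by the one-stream equation: forward from $\xi_3$, and backward from $\xi_0$ if it is slow or from $\xi_1$ if it is fast. The stream $Z_3$ is created only where the streams $(3,i)$ overlap, so its support has bounded width too. In the regions of extension, each stream is therefore disjoint from all the others. Take $a_*$ real at $s=-s_n$ and solve its equation along its rays. By (N1) and (N2), we obtain a solution $a=O(1)$ to \eqref{RS} on $|s|\leq s_n$.

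The front meets the streams only for $|s|\leq5/V$. Since the ray velocities are $\bk_j+O(R^{-50})$, all the waves are disjoint for $|s|\geq s_n-1$, and there they are beams. At $s=-s_n$ the amplitudes other than $a_G$ have $C^2$ norm at most $R^C$ and total mass $O(\eps)$. By (N1) and Gronwall's inequality, $\|a(s)\|_{C^2}\leq t_n^{C\eta}$. So Lemma \ref{lem-wkb} applies.

Let $a_L^\flat$ solve the one-stream equation whose datum at $\xi_3$ is obtained by gluing, with a cutoff, $\Phi_*$ on $\Sigma(r-\frac{19}2\eps)$ to $a_L(\xi_3)$ outside $\Sigma(r-9\eps)$. By \eqref{flat}, $|a_L^\flat-a_L|\leq h$. We define $\tilde U$ as the function of Lemma \ref{lem-wkb}, with $a_L$ changed into $a^\flat_L$ by a time cutoff on $[s_n-1,s_n]$. This adds an error $O(h)$.

The statement on the mass follows from (N1), since one integration by parts shows that the cross terms are $O(ht_n^{C\eta})$. This proves (1), and (2) follows from Lemma \ref{lem-phase}. Along the ray of $L$ with label $X$ we have
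\[
(x,y-k_L\xi)=(X_1,X_2-S'X_1)+O(R^{-9}),\qquad S':=S-k_L/V.
\]
Take $g'=a^\flat_L(\xi_3)/\Phi_*$ as a function of the label. Then (3) follows from \eqref{tame} and Lemma \ref{lem-model}. Finally, (4) follows from Lemma \ref{lem-vel}, because $\bk_*-\bk_L=V(1,S')+O(R^{-10})$. \hfill$\Box$

\section{Failure of energy scattering}\label{S4}

\noindent{\bf Proof of Theorem \ref{theo-main}.}
\emph{Step 1. Joining the lenses.} Let $n_0$ be large and let $O_n$ be the rotation by the angle $1/R_n$. Start with $x_{n_0}=(t_{n_0},0)$, $v_{n_0}=(1,0)$, $S_{n_0}=1$ and $r_{n_0}=1-\eps_{n_0}$. Take a flat beam whose profile is a cutoff $0\leq g\leq1$ supported in $\Sigma(1)$. At stage $n$, apply Proposition \ref{prop-lens} and put
\[
v_{n+1}=v_n+\sigma_nO_n\bk_L,\quad x_{n+1}=x_n+v_{n+1}(t_{n+1}-t_n),\quad S_{n+1}=S',\quad r_{n+1}=r_n-11\eps_n.
\]
Here $\sigma_n=\ell_n/\tau_n\sim t_n^{\kappa-\eta'}\leq t_n^{-0.9\eta}$ is the unit of speed. Thus $v_n$ converges to some $v$ near $(1,0)$, $|x_n|\sim t_n$, and $r_n\geq\frac12$.

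We check that the beam $L$ of stage $n$ is an $(r_{n+1},S_{n+1})$-flat beam of stage $n+1$. By the choice of $\mu_L$, its width $\ell(t)$ is the affine function with $\ell(t_n)=\ell_n$ and $\ell(t_{n+1})=\ell_{n+1}$. Hence it has the required phase, up to a constant, and its labels at the two stages differ only by a rotation. In sheared coordinates this rotation is $I+O(R_n^{-1/2})$. So $g'$ gives a function $g$ as in Definition \ref{def-flat}.

Between the two stages the profile evolves by \eqref{profile}, with the integral $\int|x|^{-b}\ell(t)^{-\alpha}dt\lesssim t_n^{3\eta}$. This gives the bound $t_n^{7\eta}\leq t_{n+1}^{4\eta}$ in $C^2$. The derivatives of this integral of orders $1,\dots,K$ with respect to the label are
\[
\la\int_{t_n}^{t_{n+1}}t^{-1-b}\ell(t)^{1-\alpha}dt\la\sigma_n\leq R_{n+1}^{-10}.
\]
So the profile is within $R_{n+1}^{-9}$ of a constant in $C^K(\Sigma(r_{n+1}))$, and the induction continues.

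We call $\{|t-t_n|\leq\tau_ns_n\}$ the $n$-th \emph{window}. Let $t_*$ be the start of the first window. On $[t_*,\infty)$, let $U$ be the sum over all $n\geq n_0$, in the original variables, of the following pieces:
\begin{itemize}
\item the incoming beams of stage $n$, before the $n$-th window;
\item the function $\tilde U$ of stage $n$, during this window;
\item the beam $L$ of stage $n$, until the next window;
\item the other outgoing beams of stage $n$, for all later times.
\end{itemize}

\emph{Step 2. The pieces have disjoint supports.} Within one stage this is part of Proposition \ref{prop-lens}. Let $i<n$ and $x_n(t)=x_n+v_n(t-t_n)$. For $t\leq t_n/2$, an incoming beam of stage $n$ lies in
\begin{equation}\label{in}
x_n(t)-\sigma_n(t_n-t)\big(O_n\bk+O(R_n^{-9})\big),
\end{equation}
at a distance at least $t_n^{9/10}$ from $x_n(t)$. For $t\leq t_n^{4/5}$ all the pieces of earlier stages lie in $|x|\lesssim t_n^{4/5}$, so they do not meet it. For $t\geq t_n^{4/5}$, an outgoing beam of stage $i$ other than $L$ lies in
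\begin{equation}\label{out}
x_n(t)+\sigma_it\big(O_i(\bk-\bk_L)+O(R_i^{-9})\big),
\end{equation}
because $|x_n(t)-x_{i+1}(t)|\lesssim\sigma_{i+1}t$. Modulo $\pi$ and up to $O(R_i^{-8})$, the direction in \eqref{out} is $R_i^{-1}+\frac\pi2$ or $R_i^{-1}+\arctan S_{i+1}$. The direction in \eqref{in} is $R_n^{-1}+\frac\pi2$ or $R_n^{-1}+\arctan S_n$. Now $S_{i+1}=R_i^{o(1)}$, and either $n=i+1$ or $S_n\geq S_{i+1}+1$. So these directions differ by at least $1/(3R_i)$, and the two beams are disjoint.

For $t\geq t_n/2$, all pieces of stage $n$ lie within $R_n^3\sigma_nt\ll\sigma_it/R_i$ of $x_n(t)$, and again they miss \eqref{out}. The same description shows that $|x|\geq t/10$ on $\supp U$, and that $|x|\gtrsim\ell_n$ on the incoming beams of stage $n$.

\emph{Step 3. Estimates.} Consider an outgoing beam of stage $n$, and the map from its label $X$ to the point $x$ at time $t$. By Proposition \ref{prop-lens}(2), the differential of this map has singular values between $ct\,t_n^{-2\eta'}$ and $t$, and its higher derivatives are $O(t)$. The integral in \eqref{profile} and its first two derivatives are $O(t_n^{C\eta})$. Therefore
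\begin{equation}\label{beambounds}
|\nabla^ka|\lesssim t^{-1-k+C\eta}\quad(k\leq2),\qquad|\nabla\varphi|\leq2,\qquad\operatorname{Lip}(\Delta\varphi)\lesssim t^{-2+C\eta},\qquad|\supp a|\lesssim t^{2+C\eta}.
\end{equation}
For incoming beams of stage $n$ the same bounds hold with $t_n$ in place of $t$. At time $t$ there are $O(\log\log t)$ outgoing beams. In the $n$-th window, the error of $\tilde U$ has $L^2$ norm $O(\tau_n^{-1}ht_n^{C\eta})$ in the original variables. By Step 2 we conclude that
\[
\|U(t)\|_{L^\infty}\lesssim t^{-1+C\eta},\qquad\|e(t)\|_{L^2}\lesssim t^{-2+C\eta},\qquad\|U(t)\|_{L^2}^2\leq4+C\sum_{n\geq n_0}\eps_n.
\]
By \eqref{beambounds}, $U$ is also bounded in $H^1$ between the windows.

We turn to \eqref{lin}. In the $n$-th window every piece is $O(\ell_n^{-1})$. For the outgoing beams of a stage $i<n$, this holds because they have dilated at least as much as the beam $L$ of that stage, and $\ell_{i+1}/t_{i+1}\geq\ell_n/t_n$. So $|x|^{-b}|U|^\alpha\lesssim\tau_n^{-1}$, and Gronwall's inequality costs a factor $e^{Cs_n}\leq t_n^\eta$.

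Between the windows $n$ and $n+1$ we apply Lemma \ref{lem-lin} with $\Theta=t_n^{C\eta}$. We take $\mu=0$ for incoming beams and $\mu=1/t$ for outgoing ones. For two rays of a beam of stage $i$, average the initial Hessian over the segment joining their labels. This shows that the difference of their velocities is a symmetric matrix times the difference of their positions. Its eigenvalues have the form $(t-t_i+P)^{-1}$, with
\[
t_i/(3m_i^2)\leq P\lesssim t_i^{1+\eta'},\qquad\text{and } P\geq3t_i/2\text{ for incoming beams}.
\]
Hence we can take $\mathcal L(t)\leq\Theta/t$ with $\int\mathcal L\leq C\eta\log t_n$, and the interval costs a factor $t_n^{C\eta}$. Since $\prod_{i\leq n}t_i\leq t_n^2$, we obtain
\[
\|w(t)\|_{L^2}\lesssim(t')^{C\eta}\|w(t')\|_{L^2},\qquad t_*\leq t\leq t'.
\]

\emph{Step 4. Conclusion.} If $\eta_0$ is small, Proposition \ref{prop-exact} gives a solution $u$ to \eqref{INLS} with $\|u(t)-U(t)\|_{L^2}\to0$. Each beam $L$, and each function $\tilde U$, has mass at least $4-C\sum_{n\geq n_0}\eps_n$. These pieces lie in $|x-tv|\lesssim t^{1-\eta/3}$. Indeed, on $[t_n,t_{n+1}]$ we have $\ell(t)\leq t^{1-\eta/2}$ and $|v_{n+1}-v|\lesssim\sigma_{n+1}\lesssim t^{-0.9\eta}$. For $n_0$ large this proves \eqref{trap}, with the smaller radius $Ct^{1-\eta/3}$.

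If $b=0$, a Galilean transformation makes $v=0$. Since $\alpha+b<2$, the scaling \eqref{scaling} with $\lambda$ small makes the $H^1$ norm of the datum as small as we wish. It changes only $v$ and the constant in the radius.

Finally, the mass of $e^{it\Delta}u_0^+$ in any disc of radius $o(t)$ tends to zero. For $u_0^+\in L^1\cap L^2$ this follows from the dispersive estimate, and in general it follows by density. Hence \eqref{trap} implies \eqref{noscat}. \hfill$\Box$

\appendix

\section{Proof of the non-resonance lemma}

\noindent{\bf Proof of Lemma \ref{lem-vel}.}
For $\sum\nu_j=1$ put $D_\nu=(\sum\nu_jk_j)^2-\sum\nu_jk_j^2$. The quantity in \eqref{dioph} is
\[
\Delta_\nu=\nu_*(\nu_*-1)V^2+D_\nu.
\]
Under the constraints $\sum\gamma_jk_j=\sum\gamma_jk_j^2=0$, it depends only on $\nu$ modulo $\Gamma$. So we may assume that $\nu_{Z_l}=0$ for $l=1,2,3$.

Let $\nu^l=\gamma^l+[Z_l]$, and write $k_{l,1}=a_l+z_l$, $k_{l,2}=a_l-z_l$. Let $k'$ be the list of the variables $k_G$, $k_L$, $k_*$, $z_l$ and $k_{l,i}$ with $i\geq3$. The linear constraints define the $k_{Z_l}$. The quadratic ones read
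\[
D_{\nu^l}=p_l(k')-8a_lz_l=0,
\]
where $p_l$ is a quadratic form with integer coefficients which contains the term $2k_{l,3}^2$. Thus $k'$ is free and $a_l=p_l/(8z_l)$. After this substitution, $\Pi_\nu=(8z_1z_2z_3)^2D_\nu$ is a polynomial in $k'$ of bounded degree with integer coefficients.

We claim that $\nu$ is resonant if $\Pi_\nu\equiv0$. Regard $D_\nu$ as a polynomial in the $a_l$. The poles $z_l^{-2}$ and $(z_lz_{l'})^{-1}$ show that it has no quadratic terms in these variables. The simple poles then show that the coefficient of $a_l$ is a multiple of $z_l$. It follows that $D_\nu=\sum c_lD_{\nu^l}$ as quadratic forms, that is,
\[
\nu_i\nu_j=\sum_lc_l\nu^l_i\nu^l_j\quad(i\neq j),\qquad\nu_i(\nu_i-1)=\sum_lc_l\nu^l_i(\nu^l_i-1).
\]
If all $c_l$ vanish, then $\nu$ is a basis vector. Suppose that $c_l\neq0$. The indices $(l,1),(l,2),(l,3)$ occur only in $\nu^l$. The first relations give $\nu_{l,i}=ce_i$ for $i\leq3$, with $c^2=c_l$. The second relations give $c=1$. The first relations with $i=(l,1)$ then give $\nu=\nu^l$, which is resonant. This proves the claim.

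The forms $D_\nu$ are invariant under adding a constant to all $k_j$, so the claim remains true after setting $k_G=0$. Hence, for non-resonant $\nu$, the polynomial $(8z_1z_2z_3)^2\Delta_\nu$ has a coefficient of modulus at least one. When $\nu_*\notin\{0,1\}$, we take the coefficient of $(z_1z_2z_3k_*)^2$.

Now give $k_L$, $k_{Z_l}$ and $k_{l,i}$, $i\geq3$, the values listed in the lemma, and let $k_*=SV$. By the relations satisfied by the $\lambda_i$, the constraints give $k_{l,1}$ and $k_{l,2}$ their listed values up to factors $1+o(1)$. This remains true when $k'$, with $k_G=0$, ranges over the cube of side $R^{-10}$ centered at this point. The center has size $O(R)$, so each of our polynomials has supremum at least $R^{-C}$ on the cube. By the Remez inequality \cite{BG}, a polynomial of bounded degree in a bounded number of variables is smaller than $\delta$ times its supremum on at most a fraction $C\delta^c$ of a cube. There are only $R^{o(1)}$ vectors $\nu$ to consider, and $|z_l|\lesssim R$. Taking for $\delta$ a suitable negative power of $R$, we find a point of the cube where all the inequalities \eqref{dioph} hold. \hfill$\Box$

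\end{document}
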